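# Clique decompositions and clique factors of hypergraphs at the order of the codegree Turán density

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $r\ge3$, we show that the minimum codegree thresholds for a $K_q^r$-decomposition and for a $K_q^r$-factor are both $1-\Theta_r(\log q/q^{r-1})$. The first result proves that the condition in the hypergraph Nash-Williams conjecture of Glock, Kühn and Osthus is sufficient. It also shows that the order they predicted is off by a factor $\log q$. The second result answers a question of Lo and Markström. For graphs, we improve Montgomery's bound on the $K_q$-decomposition threshold from $1-1/(100q)$ to $1-1/((e+o(1))q)$.

## 1. Introduction

Let $G$ be an $r$-graph on $n$ vertices with minimum codegree $\delta_{r-1}(G)$. A *$K_q^r$-decomposition* of $G$ partitions its edges into $q$-cliques, and a *$K_q^r$-factor* partitions its vertices into $q$-cliques. A *fractional decomposition* is a nonnegative weighting of the $q$-cliques that gives every edge total weight 1.

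A factor requires $q\mid n$. A decomposition requires $G$ to be *$K_q^r$-divisible*: for $0\le i<r$, the degree of every $i$-set must be divisible by $\binom{q-i}{r-i}$. The *threshold* for each structure is the infimum of those $\gamma$ for which $\delta_{r-1}(G)\ge\gamma n$ forces it, for large $n$ and subject to divisibility.

### Previous results

Fix $r\ge3$. Lo and Zhao [LZ] proved that the threshold for a single copy of $K_q^r$ is $1-\Theta_r(\log q/q^{r-1})$. The lower bound is a construction of Kostochka, Mubayi and Verstraëte [KMV].

*Decompositions.* Keevash [K] showed that the threshold is less than 1. Glock, Kühn, Lo and Osthus [GKLO] gave the upper bound $1-c/q^{2r}$. Glock, Kühn and Osthus [GKO, Conjecture 4.4] conjectured that the threshold is $1-\Theta_r(1/q^{r-1})$. This is known as the hypergraph Nash-Williams conjecture. The best upper bound so far is $1-c_{r,\varepsilon}/q^{r-1+\varepsilon}$, for any $\varepsilon>0$. It is due to Delcourt, Lesgourgues and Postle [DLP] for fractional decompositions and to Henderson and Postle [HP] for decompositions.

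*Factors.* Lu and Székely [LS] gave the upper bound $1-c/q^{r-1}$. Lo and Markström [LM, Question 1.7] asked how the threshold behaves, and in particular whether for $r=3$ it has the form $1-C\log q/q^2$ or $1-C/q^2$. The best upper bound so far is $1-c(\log q)^{1-1/(r-1)}/q^{r-1}$, due to Delcourt, Henderson, Lesgourgues and Postle [DHLP].

The intermediate problem of covering every $s$-set exactly once, for $1<s<r$, is raised in [HP].

### New results

We determine the order of all these thresholds.

**Theorem 1.** *For every $r\ge3$ there is $c>0$ such that the following holds for all $q>r$ and $n\ge n_0(q,r)$. Let $G$ be an $r$-graph on $n$ vertices with*
$$\delta_{r-1}(G)\ge\Big(1-\frac{c\log q}{q^{r-1}}\Big)n.$$

*(a) $G$ has a fractional $K_q^r$-decomposition. If $G$ is $K_q^r$-divisible, it has a $K_q^r$-decomposition.*

*(b) Let $1\le s<r$, and suppose $\binom{q-i}{s-i}$ divides $\binom{n-i}{s-i}$ for $0\le i<s$. Then some family of $q$-cliques of $G$ covers every $s$-set exactly once. In particular, if $q\mid n$ then $G$ has a $K_q^r$-factor.*

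*Each of the corresponding thresholds equals $1-\Theta_r(\log q/q^{r-1})$.*

We work with complements. Call a hypergraph $H$ on $n$ vertices *$\delta$-sparse* if its edges have sizes in $\{1,\dots,r\}$ and, for every vertex set $T$ (possibly empty), at most $\delta n$ vertices $v\notin T$ satisfy $T\cup\{v\}\in H$. An *$(s,t)$-weighting* of $H$ is a nonnegative function $w$ on its independent $t$-sets such that $\sum_{Q\supseteq S}w(Q)=1$ for every independent $s$-set $S$.

**Theorem 2.** *For every $r\ge3$ there is $c_0>0$ such that for every $q>r$ there is $\xi\in(0,1)$ with the following property. Let $n$ be sufficiently large, let $H$ be $(c_0\log q/q^{r-1})$-sparse on $n$ vertices, and let $0\le s\le r$ and $s<t\le2q$. Then $H$ has an $(s,t)$-weighting with all values in $[\xi n^{s-t},\,\xi^{-1}n^{s-t}]$.*

We deduce Theorem 1 from Theorem 2 and the supercomplex theorem of [GKLO].

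For graphs, the best known upper bound for large $q$ is Montgomery's $1-1/(100q)$ [M]. A short version of our approach improves it.

**Theorem 3.** *The $K_q$-decomposition threshold of graphs is at most $1-1/\big(eq+O(\sqrt{q\log q})\big)$.*

### Method

The key idea of Lo and Zhao is to pass to a random vertex set whose size depends only on $q$. There the complement is sparse, and its independent sets gain a logarithmic factor. We do the same with a sample of size slightly larger than $q$.

One large independent set is not enough for our purpose. We need a random one that contains all non-edges with the same probability, up to a very small error. Section 2 constructs such a set in locally expanding hypergraphs. The process is semi-random, in the tradition of [AKPSS]. Its analysis borrows the use of closures from Sherali–Adams lower bounds [BGMT].

Section 3 shows that the sample is locally expanding apart from boundedly many simple pieces. Section 4 removes those pieces and corrects the remaining error. The scheme of sampling, removing matchings and correcting comes from [M] and [DLP].

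### Conventions

Logarithms are natural. Until Section 6, $r\ge3$ is fixed, and implicit constants depend only on $r$ unless indicated.

A *leaf* of an edge set $\Gamma$ is a vertex in exactly one edge of $\Gamma$. Girth refers to Berge cycles. Two edges sharing two vertices form a cycle of length 2, and *linear* means that there is no such pair. For an $r$-graph $\Gamma$ spanning the vertex set $V(\Gamma)$,
$$2|V(\Gamma)|\le r|\Gamma|+\#\{\text{leaves of }\Gamma\}.\tag{1}$$
A set of $k\ge1$ edges with no cycle spans at least $(r-1)k+1$ vertices, so it has at least $(r-2)k+2$ leaves.

## 2. Independent sets with prescribed moments

We consider $r$-graphs $F$ with the following expansion property.

> **(E)** Every $\Gamma\subseteq F$ with $|\Gamma|\le D$ has at least $|\Gamma|/2$ leaves.

Call $\Gamma\subseteq F$ *$S$-closed* if all its leaves lie in $S$. Call $S$ *free* if no nonempty $S$-closed set has at most $2|S|$ edges.

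**Proposition 4.** *For every large integer $D$ there is $p=p(D)=\Theta\big((\log D/D)^{1/(r-1)}\big)$ with the following property. Let $F$ be a linear $r$-graph on at most $\exp(D^{1/4})$ vertices, with maximum degree at most $D$, satisfying (E). Then $F$ has a random independent set $I$ such that*
$$\big|\,p^{-|S|}\,\mathbb P(S\subseteq I)-1\big|\le e^{-(\log D)^2}$$
*for every free set $S$ with $|S|\le(\log D)^2$.*

We first write down ideal moments, which satisfy a linear recursion exactly. We then build a random set whose moments satisfy it approximately, and show that the errors stay small.

### 2.1. Setup

Put
$$K=2e^{2r+5},\qquad R=\Big\lfloor\frac{\log D}{3r\log(2r+1)}\Big\rfloor,\qquad k_i=(2r+1)^{R-i}\lceil(\log D)^2\rceil\quad(0\le i\le R),$$
$$\ell=k_0,\qquad \theta=\frac1\ell,\qquad L=R\ell,\qquad d=\frac{2rD}{L},\qquad p=\frac14\Big(\frac{R}{2rKD}\Big)^{1/(r-1)}.$$
Let $\lambda=p/(1-p)\le2p$ and $\alpha=d(4p)^{r-1}=\theta/K$. Since $\ell\le D^{1/(3r)}\lceil(\log D)^2\rceil$, we have
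$$\ell^2p\to0\quad\text{as }D\to\infty,\qquad\text{and}\qquad d\ge\sqrt D.\tag{2}$$

By the Chernoff bound, a random partition gives $V(F)=V_1\cup\dots\cup V_L$ such that every vertex has at most $d$ neighbours in each part. Order the vertices so that $V_1<\dots<V_L$. For an edge $f$, let $f^+$ be its largest vertex and let $f^-=f\setminus\{f^+\}$.

List the edges as $f_1,f_2,\dots$ in nondecreasing order of their second largest vertex, and put $F_j=\{f_1,\dots,f_j\}$. Then
$$f_j^+\notin f_i^-\qquad\text{whenever } i\le j.\tag{3}$$
Let $j_a$ be the number of edges whose second largest vertex lies in $V_1\cup\dots\cup V_a$. The edges $f_j$ with $j_{a-1}<j\le j_a$ form *round $a$*. Each vertex equals $f^+$ for at most $d$ edges of any round.

Define the following functions of a set $J\subseteq V(F)$:
$$\sigma_S=\mathbf 1[S\subseteq J],\qquad g_f=1-\prod_{u\in f^-}\frac{\sigma_u-p}{1-p}.$$
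Then $0\le g_f\le2$, and $g_f=0$ if $f^-\subseteq J$. If $f^+\in S$, expanding the product gives
$$\sigma_Sg_f=\sigma_S-\lambda^{|f\setminus S|}\sum_{T\subseteq f\setminus S}(-1)^{|f\setminus S|-|T|}\,p^{-|T|}\sigma_{S\cup T}.\tag{4}$$
Accordingly, for a function $M$ on vertex sets, define
$$(\mathcal T_fM)(S)=M(S)-\mathbf 1[f^+\in S]\,\lambda^{|f\setminus S|}\sum_{T\subseteq f\setminus S}(-1)^{|f\setminus S|-|T|}M(S\cup T).$$
This vanishes if $f\subseteq S$. Also $\|\mathcal T_fM\|_\infty\le(1+2\lambda)\|M\|_\infty$.

### 2.2. Ideal moments

**Lemma 5.** *There are numbers $N_j(S)$, for $0\le j\le|F|$ and $|S|\le\ell$, such that:*

1. *$N_0(S)=1$ and $|N_j(S)|\le2$;*
2. *$N_j(S)=0$ if $S$ contains an edge of $F_j$, and $N_j(S)=1$ if $S$ is free;*
3. *$N_j(S)=(\mathcal T_{f_j}N_{j-1})(S)$ if $j\ge1$ and $|S|\le\ell-r$.*

*Proof.* For $\Gamma\subseteq F$, put $x_v=p\prod_{f\in\Gamma:\,f^+=v}g_f$ and
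$$\Phi_\Gamma(S)=p^{-|S|}\sum_{J\supseteq S}\ \prod_{v\in J}x_v(J)\prod_{v\notin J}\big(1-x_v(J)\big).$$
The summands may be negative. Clearly $\Phi_\emptyset\equiv1$.

Let $f$ be the last edge of $\Gamma$. By (3), the variable $\sigma_{f^+}$ affects only the factor belonging to $f^+$. If $f^+\notin S$, that factor sums to 1. If $f^+\in S$, the presence of $f$ multiplies it by $g_f$. So (4) gives
$$\Phi_\Gamma=\mathcal T_f\Phi_{\Gamma-f}.\tag{5}$$
By induction, $|\Phi_\Gamma|\le(1+2\lambda)^{|\Gamma|}$, and $\Phi_\Gamma(S)=0$ if $S$ contains an edge of $\Gamma$.

Next we claim that
$$\Phi_\Gamma(S)=\Phi_{\Gamma-f}(S)\quad\text{if } f\in\Gamma \text{ contains a leaf } u\notin S \text{ of }\Gamma.\tag{6}$$
Sum over $\sigma_u$ first. If $u=f^+$, then $\sigma_u$ affects only its own factor, which sums to 1. If $u\in f^-$, then $x_u=p$. The only other factor involving $\sigma_u$ is that of $f^+$, which depends on it only through $g_f$, and affinely. The average of $g_f$ over $\sigma_u\sim\mathrm{Bernoulli}(p)$ is 1. This proves (6).

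Let $|S|\le\ell$. By (E), an $S$-closed set with at most $D$ edges has at most $2|S|$ edges. The union of two such sets is $S$-closed and has at most $4\ell\le D$ edges. Hence there is a unique maximal such set, $\mathrm{cl}(S)$. It has at most $2|S|$ edges, contains every edge inside $S$, and is monotone in $S$. Define
$$N_j(S)=\Phi_{\mathrm{cl}(S)\cap F_j}(S).$$
Properties 1 and 2 follow, since $(1+2\lambda)^{2\ell}\le2$.

Suppose $\mathrm{cl}(S)\subseteq\Gamma$ and $|\Gamma|\le D$. Then $\Gamma\cap F_j$ and $\mathrm{cl}(S)\cap F_j$ have the same largest $S$-closed subset. Repeated use of (6) reduces both to that subset, so $\Phi_{\Gamma\cap F_j}(S)=N_j(S)$. Now take $\Gamma=\mathrm{cl}(S\cup f_j)$. It contains $f_j$, and it contains $\mathrm{cl}(S')$ for all $S'\subseteq S\cup f_j$. So (5), applied to $\Gamma\cap F_j$, gives property 3. ∎

### 2.3. The random process

For $v\in V_b$ and $0\le a\le L$, put $\pi_a(v)=pe^{\theta\max(b-a,0)}$. Note that $\pi_a(v)\le pe^R\le p\ell\le1$. Write $\pi_a(S)=\prod_{v\in S}\pi_a(v)$.

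Let $J_0$ contain each vertex $v$ independently with probability $\pi_0(v)$. Given $J_{a-1}$ and $j_{a-1}\le j\le j_a$, define $J_{a,j}\subseteq J_{a-1}$ as follows. Keep the vertices of $J_{a-1}$ that lie in $V_1\cup\dots\cup V_{a-1}$. Go through its other vertices in increasing order, and keep $v$ with probability
$$\min\Big\{1,\ e^{-\theta}\prod_{j_{a-1}<i\le j:\ f_i^+=v}g_{f_i}\Big\}.\tag{7}$$
Each $g_{f_i}$ is evaluated using the decisions already made. Put $J_a=J_{a,j_a}$.

The set $J_{a,j}$ contains no edge of $F_j$. In particular, $I=J_L$ is independent. Define
$$M_{a,j}(S)=\frac{\mathbb P(S\subseteq J_{a,j})}{\pi_a(S)},\qquad M_a(S)=\frac{\mathbb P(S\subseteq J_a)}{\pi_a(S)}.$$
Then $M_0\equiv1$ and $M_{a,j_{a-1}}=M_{a-1}$.

**Lemma 6.** *Let $j_{a-1}<j\le j_a$. If $f_j^+\notin S$, then $M_{a,j}(S)=M_{a,j-1}(S)$. If $f_j^+\in S$, $h\ge1$ and $|S|+rh\le\ell$, then*
$$\big|M_{a,j}(S)-(\mathcal T_{f_j}M_{a,j-1})(S)\big|\le2e\,(2/K)^h\max_{|S'|\le|S|+rh}M_{a-1}(S').$$

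*Proof.* Let $v=f_j^+$. The rules for $J_{a,j-1}$ and $J_{a,j}$ differ only at $v$. By (3), the decision at $v$ influences no other decision in either rule. This proves the first statement.

Now let $v\in S$. For each edge $f$ of round $a$ with $f^+=v$, put
$$y_f=\sum_{T\subsetneq f^-}\lambda^{r-1-|T|}\,\mathbf 1[T\subseteq J_{a-1}].$$
Then $y_f\le2^rp$, and $g_f(J)\le1+y_f$ for every $J\subseteq J_{a-1}$. Let $\mathcal B$ be the event that $\sum_fy_f>\theta$. It is determined by $J_{a-1}$.

Outside $\mathcal B$, the second entry of the minimum in (7) is at most 1 at $v$, in both rules. Hence, outside $\mathcal B$,
$$\mathbb P(S\subseteq J_{a,j}\mid J_{a-1})=\mathbb E\big[(\sigma_Sg_{f_j})(J_{a,j-1})\mid J_{a-1}\big].$$
On $\mathcal B$, the two sides differ by at most $2\cdot\mathbf 1[S\subseteq J_{a-1}]$. Since $\pi_a=p$ on $f_j^-$, identity (4) bounds the quantity in the lemma by
$$2\,\mathbb P(S\subseteq J_{a-1},\,\mathcal B)/\pi_a(S).$$

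By linearity, the sets $f^-$ under consideration are pairwise disjoint. Discard the at most $|S|$ of them that meet $S$. On $\mathcal B$, the sum of $y_{e_1}\cdots y_{e_h}$ over ordered tuples of distinct remaining edges is at least
$$\big(\theta-(|S|+h)2^rp\big)^h\ge(\theta/2)^h,$$
by (2). Multiply this sum by $\mathbf 1[S\subseteq J_{a-1}]$, expand, and take expectations. Write $\overline M$ for the maximum in the statement. Since $\pi_{a-1}\le2p$ on each $f^-$, we get
$$\mathbb P(S\subseteq J_{a-1},\,\mathcal B)\le(2/\theta)^h\big(d(\lambda+2p)^{r-1}\big)^h\,\pi_{a-1}(S)\,\overline M\le(2/K)^h\,\pi_{a-1}(S)\,\overline M.$$
Finally, $\pi_{a-1}(S)\le e^{\theta|S|}\pi_a(S)\le e\,\pi_a(S)$. ∎

### 2.4. Proof of Proposition 4

Put $E_0(u)=0$ and
$$E_a(u)=\max\big\{|M_{a,j}(S)-N_j(S)|:\ |S|\le u,\ j_{a-1}\le j\le j_a\big\}.$$
We prove by induction on $i$ that
$$E_{i\ell}(k_i)\le e^{-k_i}\qquad(0\le i\le R).\tag{8}$$
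The case $i=R$ gives the proposition, because $\pi_L\equiv p$. The case $i=0$ is trivial.

Assume (8) for some $i<R$. Put $a_0=i\ell$ and $k=k_{i+1}$, so that $k_i=(2r+1)k\le\ell$. Let $a_0<a\le a_0+\ell$. We have $J_{a,j}\subseteq J_{a_0}$ and $\pi_{a_0}(v)\le e\,\pi_a(v)$. Therefore, for $|S|,u\le(2r+1)k$,
$$M_{a,j}(S)\le e^{|S|}M_{a_0}(S)\le3e^{|S|},\qquad E_a(u)\le5e^u.\tag{9}$$
For $|S|\le(r+1)k$, the error in Lemma 6 with $h=k$ is thus at most
$$2e\cdot e^{-(2r+5)k}\cdot3e^{(2r+1)k}=6e^{1-4k}.$$

We claim that, for $u\le(r+1)k$,
$$E_a(u)\le E_{a-1}(u)+2u\alpha\,E_a(u+r)+6ud\,e^{1-4k}.\tag{10}$$
Fix $j$, and fix $S$ with $|S|\le u$. If $S$ contains an edge of $F_j$, then $M_{a,j}(S)=N_j(S)=0$. Otherwise, subtract the recursions of Lemmas 5 and 6 and telescope from $j_{a-1}$ to $j$. Only the at most $ud$ edges $f$ with $f^+\in S$ contribute. Each contributes at most
$$(4p)^{|f\setminus S|}E_a(u+r)+6e^{1-4k}.$$
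For the edges with $|f\cap S|=1$, the coefficients $(4p)^{|f\setminus S|}$ sum to at most $u\alpha$. By linearity there are at most $u^2$ other edges, and none lies inside $S$. Their coefficients sum to at most $4pu^2\le u\alpha$, by (2). This proves (10).

Now sum (10) over the rounds. Since $k\ge(\log D)^2$, we have $e^{-(2r+1)k}+6\ell^2d\,e^{1-4k}\le e^{-3k}$. Hence
$$E_a(u)\le e^{-3k}+2(r+1)k\alpha\sum_{a_0<a'\le a}E_{a'}(u+r)\qquad\text{for }u\le(r+1)k.$$
Apply this inequality $k$ times, starting from $u=k$ and $a=a_0+\ell$, and then apply (9). For $h\le k$, the number of nonincreasing sequences of $h$ rounds in $(a_0,a_0+\ell]$ is $\binom{\ell+h-1}{h}\le(2\ell)^h/h!$. Put
$$x=4(r+1)k\alpha\ell=4(r+1)k/K\le e^{-r-4}k.$$
Using $k!\ge(k/e)^k$, we obtain
$$E_{a_0+\ell}(k)\le e^{-3k}\sum_{h<k}\frac{x^h}{h!}+5e^{(r+1)k}\frac{x^k}{k!}\le e^{-2k}+5e^{-2k}\le e^{-k}.$$
This completes the induction. ∎

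## 3. The structure of a sample

A *parity class* is either a matching whose edges have size at least 2, or a set of $r$-edges each containing at least $r-1$ leaves of that set.

**Lemma 7.** *There is an integer $b=b(r)$ such that the following holds for every sufficiently small $\varepsilon=\varepsilon(r)>0$ and all large $m$. Let $D$ be an integer with $m^{\varepsilon/3}\le D\le m^\varepsilon$, and put $\delta=D/(20m^{r-1})$. Let $H$ be $\delta$-sparse on $n\ge2m$ vertices, with no edges of size 1. Let $|S|\le r$, and let $U$ be a uniformly random $m$-set containing $S$.*

*With probability $1-O(m^{-4r})$, the edges of $H[U]$ can be partitioned into $b$ possibly empty parity classes and an $r$-graph $F_0$ that has maximum degree at most $D$, has girth greater than $80r$, and satisfies (E).*

We call a set $U$ with such a partition *good*.

*Proof.* Let $F$ be the set of $r$-edges of $H[U]$. A sequence of sets is *growing* if each set has an element lying in no earlier set. For $X\subseteq U$, let $\mathrm{rk}(X)$ be the maximum length of a growing sequence of edges of $F[X]$, and put
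$$\phi(X)=(r-1)\,\mathrm{rk}(X)-|X|.$$
Let $B=r^2+4r+1$, $g=30r^2$ and $W=r^2g+2r$.

**Step 1: four likely properties.** Generate $U$ as a sequence of $m$ distinct vertices, beginning with those of $S$. Fix a growing sequence of $k$ sets of positions, and choose a new position in each. Reveal the sets in order, with the chosen position last each time. At most $r$ chosen positions belong to $S$. Each other one completes an edge with conditional probability at most $2\delta$. So all $k$ sets are edges with probability at most
$$(2\delta)^{k-r}\le m^{r^2}(2\delta)^k.$$
By union bounds, each of the following fails with probability $O(m^{-4r})$.

**(P1)** *Every $X\subseteq U$ with $|X|\le BW$ has $\phi(X)<B$.*

The failure probability is $O(m^{r^2-B}D^{BW})$, and $D^{BW}\le m$ for small $\varepsilon$.

**(P2)** *For $g\le k\le D$, every growing sequence of $k$ edges of $F$ spans at least $(r-5/4)(k+1)$ vertices.*

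Choose the union first and then the edges. For a given $k$, the failure probability is at most
$$m^{(r-5/4)(k+1)}(rk)^{rk}m^{r^2}(2\delta)^k\le m^{r^2+r}\big(m^{-1/4}(rD)^{r+1}\big)^k\le m^{r^2+r-k/8}.$$
Now sum over $k\ge g$, using $g\ge8(r^2+5r)$.

**(P3)** *No vertex lies in $D$ edges of $F$ that are otherwise pairwise disjoint.*

The failure probability is at most $m^{r^2+1}(2\delta m^{r-1})^D/D!\le m^{r^2+1}(e/10)^D$.

**(P4)** *No growing sequence of $2B$ edges of size less than $r$ has a common vertex.*

The failure probability is $O\big(m^{r^2+1}(D/m)^{2B}\big)$.

Assume (P1)–(P4). By (P4), the edges of size less than $r$ through any one vertex span $O(1)$ vertices. These edges therefore have maximum degree $O(1)$, and they split into $O(1)$ matchings.

**Step 2: a set meeting all short cycles.** The function $\phi$ is superadditive on disjoint sets. Also,
$$\phi(X\cup f)\ge\phi(X)+|f\cap X|-1\qquad\text{for }f\in F,\ f\not\subseteq X.\tag{11}$$
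Starting from the empty set, add at most $W$ vertices at a time so as to increase $\phi$, for as long as possible. By (P1) this stops after fewer than $B$ steps. We obtain a set $Z_0$ with $|Z_0|\le BW$ and
$$\phi(X)\le\phi(Z_0)\qquad\text{whenever }X\supseteq Z_0\text{ and }|X\setminus Z_0|\le W.\tag{12}$$

A *ring* is a nonempty set of $k\le g$ edges of $F$, each containing a leaf of that set, which spans at most $(r-1)k$ vertices. Take a maximal family of vertex-disjoint rings $C_1,C_2,\dots$ avoiding $Z_0$. Put $Z_i=V(C_i)$ and $Z=\bigcup_{i\ge0}Z_i$. Every ordering of a ring is growing, so $\phi(Z_i)\ge0$.

Let $F_0$ consist of the edges of $F$ disjoint from $Z$. A shortest Berge cycle is either a pair of edges sharing at least two vertices or a loose cycle. If its length is at most $g$, it is a ring. Hence $F_0$ has girth greater than $g\ge80r$. By (P3), its maximum degree is at most $D$.

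Suppose $\Gamma\subseteq F_0$ is a minimal violation of (E). It contains a cycle, so $|\Gamma|>g$. Every nonempty proper subset of $\Gamma$ has a leaf. So $\Gamma$ with one edge removed can be ordered as a growing sequence: delete edges containing leaves one at a time, and reverse the order. On the other hand, (1) gives
$$|V(\Gamma)|<(r/2+1/4)|\Gamma|\le(r-5/4)|\Gamma|.$$
This contradicts (P2). Thus $F_0$ satisfies (E).

**Step 3: the edges of $F$ meeting $Z$.** Call $X$ *basic* if it is the union of $Z_0$ and at most $r$ other sets $Z_i$. A basic set has $\phi(X)\ge\phi(Z_0)$. By (11) and (12),
$$\text{an edge of } F \text{ with two vertices in a basic set lies inside that set.}\tag{13}$$
So an edge meeting $Z$ either has exactly one vertex in $Z$ or lies inside $Z$.

*Edges with exactly one vertex in $Z$.* For two such edges $f,f'$, the sets $f\setminus Z$ and $f'\setminus Z$ are equal or disjoint. Otherwise, take a basic $X$ containing $(f\cup f')\cap Z$. Two applications of (11) give $\phi(X\cup f\cup f')>\phi(X)$, contrary to (12).

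By (P1), every $(r-1)$-set lies in fewer than $B+r$ edges of $F$. So these edges split into $O(1)$ classes in each of which the sets $f\setminus Z$ are pairwise disjoint. These are parity classes.

*Edges inside $Z$.* There are $O(1)$ edges inside $Z_0$, and each is a parity class by itself. Suppose $f\subseteq Z$ meets $Z_i$ for some $i\ge1$. We claim that $|f\cap Z_i|\ge2$.

Suppose instead that $f\cap Z_i=\{v\}$. Let $X$ be the union of $Z_0$ and the sets $Z_j$, $j\ne i$, that meet $f$. List a longest growing sequence in $X$, then $f$, then an edge of $C_i$ containing $v$, and then the other edges of $C_i$. This sequence is growing. Hence $\phi(X\cup Z_i)\ge\phi(X)+r-1$, contrary to (12).

By the claim and (13), we have $f\subseteq Z_0\cup Z_i$ and $|f\cap Z_0|\le1$. There are $O(1)$ such edges for each $i$. Taking at most one for each $i$ gives a parity class, so $O(1)$ classes suffice. ∎

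## 4. Proof of Theorem 2

For matchings, the distribution in the next lemma is used in [DLP].

**Lemma 8.** *For every parity class $\mathcal M$ on $U$, there is a random set $J\subseteq U$ containing no edge of $\mathcal M$ such that:*

1. *$\mathbb P(S\subseteq J)=2^{-|S|}$ whenever $|S|\le r$ and $S$ contains no edge of $\mathcal M$;*
2. *$\mathbb P(|Y\cap J|<|Y|/8)\le e^{-|Y|/16}$ for every $Y\subseteq U$.*

*Proof.* Choose $z\in\mathbb F_2^U$ uniformly subject to $\sum_{v\in f}z_v=1$ for all $f\in\mathcal M$. These equations are independent, because each edge has a leaf. Let $J=\{v:z_v=0\}$.

The restriction of $z$ to $S$ is uniform unless the sum of some nonempty set of edge indicators is supported in $S$. Such a support either contains an edge or has at least $2r-2>r$ elements. This proves the first statement.

For the second, choose one leaf in each edge, outside $Y$ if possible. The unchosen coordinates are independent and uniform. Each edge has at least two leaves, so at least half of $Y$ is unchosen. Now apply Hoeffding's inequality. ∎

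Next we correct small errors. Similar corrections appear in [M], [GKLO] and [DLP].

**Lemma 9.** *Let $0\le s<t$, $\gamma=\frac14(t+s)^{-2s}$ and $a>0$. Suppose that a hypergraph $H$ on $n$ vertices has a random independent set $I$ with*
$$\mathbb P(S\subseteq I,\ |I|\ge t+s)=(1\pm\gamma)a$$
*for every independent $s$-set $S$. Then $H$ has an $(s,t)$-weighting $w$ with*
$$\gamma n^{s-t}\le w(Q)\le\gamma n^{s-t}+2n^sa^{-1}\max_{|X|=t+s}\mathbb P(X\subseteq I).$$

*Proof.* For each independent $(t+s)$-set $X$, put
$$z(X)=a^{-1}\sum_{A\supseteq X}\mathbb P(I=A)\binom{|A|-s}{t}^{-1}.$$
Then $\zeta(S):=\sum_{X\supseteq S}z(X)=1\pm\gamma$ for each independent $s$-set $S$. Let $u(S)$ be $\gamma n^{s-t}$ times the number of independent $t$-sets containing $S$, so that $0\le u(S)\le\gamma$. Put $y(S)=(1-u(S))/\zeta(S)$. Then $|y(S)-1|\le4\gamma$.

For each $X$, consider the linear system
$$\sum_{Q:\ S\subseteq Q\subseteq X,\ |Q|=t}\psi_X(Q)=y(S)\qquad(S\subseteq X,\ |S|=s).$$
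Index each unknown by $X\setminus Q$. The matrix is then the disjointness matrix of the $s$-subsets of $X$. Its eigenvalues are $(-1)^j\binom{t-j}{s-j}$ for $0\le j\le s$ (see [Lov]), so its inverse has operator norm at most 1. For $y\equiv1$ the solution is the constant $\binom ts^{-1}$. Hence
$$\Big|\psi_X(Q)-\binom ts^{-1}\Big|\le4\gamma\binom{t+s}{s}^{1/2}\le\binom ts^{-1},$$
and $0\le\psi_X\le2$. Set
$$w(Q)=\gamma n^{s-t}+\sum_{X\supseteq Q}z(X)\psi_X(Q).$$
The total weight on $S$ is $u(S)+\zeta(S)y(S)=1$. The stated bounds on $w$ follow. ∎

*Proof of Theorem 2.* We may assume that $q$ is large in terms of $r$. Indeed, the conclusion for one large $q$ gives it for all smaller $q$ after decreasing $c_0$. We may also assume that there are no edges of size 1. Deleting those vertices keeps at least half of the vertices and changes only the constants.

Take $b$ and a small $\varepsilon$ as in Lemma 7. Put
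$$D=\lfloor q^\varepsilon\rfloor,\qquad p=p(D),\qquad m=\lceil6\cdot8^bq/p\rceil,\qquad\rho=2^{-b}p.$$
Then $3q\le m\le q^{8/7}$, $\ m^{\varepsilon/3}\le D\le m^\varepsilon$, $\ pm\ge m^{7/8}$ and $\rho\ge1/m$. Moreover,
$$\frac{D}{20m^{r-1}}=\Theta\Big(\frac{Dp^{r-1}}{q^{r-1}}\Big)=\Theta\Big(\frac{\log q}{q^{r-1}}\Big).$$
So Lemma 7 applies to $H$ if $c_0$ is small.

Choose a uniformly random $m$-set $U$. If $U$ is not good, put $I=\emptyset$. If it is good, fix a partition as in Lemma 7. Apply Proposition 4 to $F_0$, on the vertex set $U$, to get $I_0$. Independently apply Lemma 8 to the parity classes to get $I_1,\dots,I_b$. Then $I=I_0\cap I_1\cap\dots\cap I_b$ is independent in $H$.

*Inclusion probabilities.* Condition on a good $U$. Let $S\subseteq U$ be independent in $H$, with $|S|\le r$. A nonempty set of at most $2r$ edges of $F_0$ has no cycle. So it is either a single edge or has at least $2r-2>r$ leaves. Thus $S$ is free, and
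$$\mathbb P(S\subseteq I\mid U)=(1+O(m^{-4r}))\rho^{|S|}.\tag{14}$$

*Size.* Still conditioning on $U$, let $h=40r$. Greedily colour $U$ with at most $(rD)^{2h}\le m^{1/4}$ colours, so that distinct vertices within distance $2h$ in $F_0$ get different colours.

Every set $S$ of at most $h$ vertices in a colour class $Y$ is free. Indeed, a component of an $S$-closed set with at most $2h$ edges would have no cycle and at most one leaf, which is impossible.

By expanding, $\mathbb E(|I_0\cap Y|-p|Y|)^h$ differs from the corresponding binomial moment by at most $(2m)^he^{-(\log D)^2}\le1$. It is therefore $O(m^{h/2})$. By Minkowski's inequality, the $L^h$-norm of $|I_0|-pm$ is $O(m^{3/4})$. Markov's inequality gives
$$\mathbb P(|I_0|<pm/2\mid U)=O(m^{-h/8})=O(m^{-5r}).$$
Since $pm/2\ge8^b\cdot3q$, applying the second part of Lemma 8 a total of $b$ times gives
$$\mathbb P(|I|<3q\mid U)=O(m^{-5r}).\tag{15}$$

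*Conclusion.* We have $t+s\le3q$ and $\rho^s\ge m^{-r}$. By Lemma 7, (14) and (15), every independent $s$-set $S$ satisfies
$$\mathbb P(S\subseteq I,\ |I|\ge t+s)=(1+O(m^{-4r}))\,a,\qquad a=\rho^s\binom ms\Big/\binom ns.$$
Since $\gamma\ge m^{-2r}/4$, Lemma 9 applies. Finally, $\mathbb P(X\subseteq I)\le\mathbb P(X\subseteq U)\le(m/n)^{|X|}$, and $m$ depends only on $q$ and $r$. So all the weights are $\Theta_{q,r}(n^{s-t})$. ∎

## 5. Proof of Theorem 1

The fractional statement is Theorem 2 for the complement of $G$, with $s=r$ and $t=q$.

### 5.1. The supercomplex theorem

A *complex* $\mathcal K$ is a family of sets closed under taking subsets, and $\mathcal K^{(i)}$ denotes its $i$-sets. The link $\mathcal K(A)$ is the complex $\{Q\subseteq V\setminus A:Q\cup A\in\mathcal K\}$ on $V\setminus A$. An intersection of complexes is taken on the intersection of their vertex sets.

For $0\le u<t$, a complex $\mathcal L$ on $n$ vertices is an *$(\eta,\xi,t,u)$-complex* in the sense of [GKLO] provided there is $Y\subseteq\mathcal L^{(t)}$ such that the following hold.

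* **Regularity.** For some $d\ge\xi$, every $S\in\mathcal L^{(u)}$ lies in $(d\pm\eta)n^{t-u}$ members of $Y$.
* **Density.** Every $S\in\mathcal L^{(u)}$ lies in at least $\xi n^t$ members of $\mathcal L^{(t+u)}$ all of whose $t$-subsets are in $Y$.
* **Extendability.** There is a set $X$ of at least $\xi n$ vertices such that every $u$-set $S\subseteq X$ lies in at least $\xi n^{t-u}$ sets of size $t$ whose $u$-subsets other than $S$ all belong to $\mathcal L$.

A complex $\mathcal K$ is an *$(\eta,\xi,q,s)$-supercomplex* if $\bigcap_{A\in\mathcal A}\mathcal K(A)$ is an $(\eta,\xi,q-i,s-i)$-complex for all $0\le i\le s$ and all $\mathcal A\subseteq\mathcal K^{(i)}$ with $1\le|\mathcal A|\le2^i$.

**Theorem 10** ([GKLO]; see Theorem 3.8 of arXiv:1706.01800). *For $q>s\ge1$ and $\xi>0$ there are $\eta>0$ and $n_0$ such that the following holds. Let $\mathcal K$ be an $(\eta,\xi,q,s)$-supercomplex on $n\ge n_0$ vertices such that $\mathcal K^{(s)}$ is $K_q^s$-divisible. Then some subfamily of $\mathcal K^{(q)}$ covers every member of $\mathcal K^{(s)}$ exactly once.*

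### 5.2. Existence

Put $c=c_0/(2\cdot4^r)$ and $\delta=c\log q/q^{r-1}$. The complement $H$ of $G$ is $\delta$-sparse. Let $\mathcal K$ be its complex of independent sets, and let $1\le s\le r$. Take $\xi$ from Theorem 2 and put $\xi'=\frac12\xi^{1+2\binom{q+r}{r}}$.

We show that $\mathcal K$ is an $(\eta,\xi',q,s)$-supercomplex for every fixed $\eta>0$ and large $n$. Theorem 10 then gives (a) when $s=r$, and (b) when $s<r$.

Fix $i$ and $\mathcal A$. Put $t=q-i$, $u=s-i$, $V'=V(G)\setminus\bigcup\mathcal A$ and $n'=|V'|$. Then $\mathcal L=\bigcap_{A\in\mathcal A}\mathcal K(A)$ is the complex of independent sets of
$$H'=\{f\setminus A:\ A\in\mathcal A,\ f\in H,\ f\subseteq V'\cup A\}.$$
The edges of $H'$ are nonempty, since each $A$ is independent, and they have size at least $r-i\ge u$. There are at most $4^r$ choices for the pair $(A,f\cap A)$. So $H'$ is $(2\cdot4^r\delta)$-sparse, and Theorem 2 applies to $H'$ and to every subset of its edges.

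*Regularity.* Let $w$ be a $(u,t)$-weighting of $H'$ from Theorem 2. Put each independent $t$-set $Q$ into $Y$ independently with probability $\xi(n')^{t-u}w(Q)\in[\xi^2,1]$. By the Chernoff bound, regularity holds with $d=\xi$, with probability $1-o(1)$.

*Density.* Apply Theorem 2 with $t+u$ in place of $t$. The upper bound on the weights shows that each independent $u$-set $S$ lies in at least $\xi(n')^t$ independent $(t+u)$-sets. The expected number of these whose $t$-subsets are all in $Y$ is at least $2\xi'(n')^t$.

For $0\le j\le u$, there are $O_q(n^{t-j})$ sets $Q$ of size $t$ with $|Q\cap S|=j$, and each affects this number by at most $n^j$. The sum of the squared effects is $O_q(n^{t+u})$. By McDiarmid's inequality, the number is below $\xi'(n')^t$ with probability at most $\exp(-\Omega_q(n^{t-u}))$. Since $t>u$, a union bound gives density with probability $1-o(1)$.

*Extendability.* Take $X=V'$. Given a $u$-set $S$, apply Theorem 2 to the hypergraph formed by the $u$-edges of $H'$ other than $S$. It shows that $S$ lies in at least $\xi(n')^{t-u}$ sets of size $t$ containing none of those edges. Since $H'$ has no edges of size less than $u$, these sets are as required.

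### 5.3. Sharpness

By [KMV, LZ], there is $C=C(r)$ such that for all large $n_1$ there is an $r$-graph $H_1$ on $n_1$ vertices with no independent $q$-set and maximum codegree at most $\delta_1n_1$, where $\delta_1=C\log q/q^{r-1}$. We may assume $\delta_1<1$. The complement of $H_1$ has no $q$-clique. This gives the lower bounds for (b) and for fractional decompositions.

For decompositions we need a divisible example. Let $N=r!\,q!$. Replace each vertex of $H_1$ by a class of $N$ vertices, and each edge by the complete $r$-partite $r$-graph on its classes. Add $r-1$ isolated vertices. Let $G$ be the complement, which has $n=Nn_1+r-1$ vertices.

Every codegree of $G$ is a multiple of $N$ and is at least $(1-\delta_1)Nn_1$. The degree of an $i$-set is a sum of codegrees divided by $r-i$, so it is a multiple of $q!$. Hence $G$ is $K_q^r$-divisible.

Every $q$-clique of $G$ contains an added vertex or two vertices of one class. Only $O_q(n^{r-1})$ edges contain an added vertex or two vertices of one class. So $G$ has $O_q(n^{r-1})$ edge-disjoint $q$-cliques, which is too few for a decomposition. This completes the proof of Theorem 1. ∎

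## 6. Graphs: proof of Theorem 3

For graphs, Shearer's measure [S] is a random independent set with exactly the moments we need. We include its short construction.

Let $q$ be large and put $\mu=q+1+6\sqrt{q\log q}$. Let $G$ be a graph on $n$ vertices with minimum degree at least $(1-1/(e\mu))n$. Let $H$ be its complement, with maximum degree $\Delta$ and closed neighbourhoods $N[\cdot]$. We find a fractional $K_q$-decomposition of $G$, so we may assume $\Delta\ge1$. Put $p=\mu/n$, and note that $p\le1/(e(\Delta+1))$.

For $W\subseteq V$ and $0\le x\le p$, let $Z_W(x)=\sum_S(-x)^{|S|}$, where $S$ runs over the independent sets of $H[W]$. For $v\in W$,
$$Z_W=Z_{W-v}-xZ_{W\setminus N[v]}.$$
By induction on $|W|$, we have $Z_W\ge\frac{\Delta}{\Delta+1}Z_{W-v}>0$. Indeed, the induction hypothesis gives $Z_{W\setminus N[v]}\le(1+1/\Delta)^\Delta Z_{W-v}\le eZ_{W-v}$.

The recursion now shows that $Z_W$ decreases as $W$ grows. Hence $Z_W\le(1-x)Z_{W-v}$, and so $Z_W(x)\le e^{-x|W|}$.

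For independent $A$, put $\mathbb P(I=A)=p^{|A|}Z_{V\setminus N[A]}(p)$. By Möbius inversion, this is a probability distribution with $\mathbb P(S\subseteq I)=p^{|S|}$ for every independent $S$. For an edge $S$ of $G$ and $y=3\sqrt{\log q/q}$,
$$\mathbb E\big[(1-y)^{|I|-2}\mid S\subseteq I\big]=Z_{V\setminus N[S]}(yp)\le e^{-y(\mu-1)}.$$
Markov's inequality and the bound $-\log(1-y)\le y+y^2$ give
$$\mathbb P(|I|<q+2\mid S\subseteq I)\le\exp\big(qy^2-y(\mu-1-q)\big)=q^{-9}.$$
Lemma 9, with $s=2$, $t=q$ and $a=p^2$, gives a fractional $K_q$-decomposition of $G$. For graphs, the $K_q$-decomposition threshold equals its fractional counterpart [GKLMO]. The theorem follows. ∎
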